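\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\e{\varepsilon}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\M{\mathbb M}
\def\Z{\mathbb Z}
\def\N{\mathcal N}
\def\m{\mathfrak m}
\def\one{\mathbf 1}
\def\sgn{\operatorname{sgn}}

\title{The sharp constant in the essential singularity\\ of the slow bond TASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
One bond of rate $r<1$ lowers the maximal current of the totally asymmetric simple exclusion process. Costin, Lebowitz, Speer and Troiani predicted that the loss behaves like $e^{-a/(1-r)}$ as $r\uparrow1$. Earlier work showed that it is positive \cite{BSS} and smaller than every power of $1-r$ \cite{SSZ}. We prove that it equals $\exp(-(a+o(1))/(1-r))$ with $a=8/(3\kappa)$, where $\kappa>0$ is the curvature at the origin of the mean of the KPZ fixed point started from a Bessel process plus a Brownian motion. The proof derives a renormalization equation for the strength of the defect, with its exact leading coefficient. Its main tool is a change of measure on Busemann increments, combined with the duality of geodesics as in \cite{Shen}.
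\end{abstract}

\section{Introduction and results}

A microscopic defect can change the macroscopic behavior of a driven system. In the Kardar--Parisi--Zhang (KPZ) class, a defect along a line is a borderline case. An optimal path of length $n$ visits the line about $n^{1/3}$ times, and its weight also fluctuates by $n^{1/3}$. To first order, a weak defect therefore looks equally weak on every scale. Its effect is decided by second order corrections, accumulated over many scales. We compute these corrections for the slow bond problem.

\subsection{The slow bond model}

In the totally asymmetric simple exclusion process (TASEP), particles on $\Z$ jump one step to the right at rate one if the target is empty. Give one bond the rate $r=1/(1+\e)$, and let $j(r)$ be the maximal stationary current.

We use the equivalent last-passage model on $\{(x,t)\in\Z^2:x+t\text{ even}\}$. The vertices with second coordinate $t$ form \emph{row} $t$, and paths take steps $(\pm1,1)$. The weights $\omega_v$ are i.i.d.\ Exp(1). The weight of a path includes its first vertex and excludes its last. Let $T(v,v')$ be the largest weight of a path from $v$ to $v'$; a maximizer is a \emph{geodesic}. For a field of rewards $W\ge0$, define $T^W$ in the same way from $\omega+W$. The slow bond corresponds to
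\[D_{(x,t)}=\e\,\omega_{(x,t)}\one\{x=0\}.\]
By \cite{Sep} and \cite[Appendix A]{CLST},
\begin{equation}\label{current}
j\Big(\frac1{1+\e}\Big)=\frac1{4+2\Xi(\e)},\qquad \Xi(\e)=\lim_{n\to\infty}\frac{\E T^D((0,0),(0,2n))}{2n}-2 .
\end{equation}

\subsection{The constant}

Let $\mathcal R$ be a two-sided three-dimensional Bessel process, $\mathcal B$ a two-sided standard Brownian motion, both zero at the origin, and $\mathcal A$ the stationary Airy$_2$ process. Take them independent and set
\[\m(x)=\E\max_{y\in\mathbb R}\big\{\mathcal R(y)+\mathcal B(y)+\mathcal A(y)-(y-x)^2\big\},\qquad \kappa=\m''(0).\]
Thus $\m$ is the mean at time one of the KPZ fixed point started from $\mathcal R+\mathcal B$. It is smooth by Lemma \ref{smooth}.

\subsection{Main results}

\begin{theorem}\label{main1}
We have $\kappa>0$ and
\[\lim_{r\uparrow1}\,(1-r)\log\Big(\frac14-j(r)\Big)=-\frac8{3\kappa}.\]
\end{theorem}

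The second theorem locates the length at which the defect becomes visible. Define the \emph{gain} $X^W(v,v')=T^W(v,v')-T(v,v')$, and let $X^W[s,t]$ be its supremum over vertices between rows $s$ and $t$ that are joined by a path. We omit the superscript when $W=D$. A \emph{scale} is one of the numbers $2,4,8,\dots$. For scales $m,n$ put
\[b(n)=\E X[0,n],\qquad \lambda(n)=\lambda_\e(n)=\max_{m\le n}\,m^{-1/3}b(m).\]

\begin{theorem}\label{main2}
We have $\kappa>0$. Suppose that $\e\to0$ and $\e\log n\to\theta$. If $\theta<4/\kappa$, then $\lambda_\e(n)=O(\e)$. If $\theta>4/\kappa$, then $\lambda_\e(n)\to\infty$.
\end{theorem}

\begin{remark}
Theorem \ref{main1} is a statement on the logarithmic scale. We do not determine the prefactor, and we do not evaluate $\kappa$ numerically. The estimate $a\approx2$ of \cite{CLST} corresponds to $\kappa\approx4/3$.
\end{remark}

Section \ref{prelim} constructs an environment with a bi-infinite geodesic. Section \ref{pf1} deduces Theorem \ref{main1} from Theorem \ref{main2}. In Section \ref{pf2} we define an effective strength $g(n)$ of the defect, and show that it starts at $2\e$ and follows $dg/d\log n=\kappa g^2/8$. The supporting lemmas are proved in Section \ref{lemmas}.

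\subsection{Relation to the earlier literature}

Janowsky and Lebowitz \cite{JL} introduced the problem. From a series expansion, Costin, Lebowitz, Speer and Troiani \cite{CLST} conjectured that $1/4-j(r)\simeq\gamma e^{-a/(1-r)}$. The picture of a marginally relevant defect with a quadratic flow comes from physics; see Hwa and Nattermann \cite{HN}. The best published bounds that we know are the following.
\begin{itemize}
\item \textbf{Lower bounds:} Basu, Sidoravicius and Sly \cite{BSS} proved that $\Xi(\e)>0$, by collecting gains from nearly optimal paths on many scales. As noted in \cite{SSZ}, their argument would give at best $e^{-C/\e^2}$.
\item \textbf{Upper bounds:} Sarkar, Sly and Zhang \cite{SSZ} proved that $\Xi(\e)=O(\e^p)$ for every $p$. They left the predicted order open.
\end{itemize}

Our method comes from Shen's lower bound for transversal fluctuations \cite{Shen}. There, Busemann increments on one line are tilted in windows at a controlled Radon--Nikodym cost, and duality controls the geodesics on both sides of the line. These devices go back to \cite{BS,Pim,SS}. We use tilts to bound the probability of near ties, to steer a geodesic through prescribed intervals, and to compute the response to a smooth potential exactly. We use duality to prove a law of large numbers for the gain, and to identify $\m$.

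Other borrowed ideas are as follows. Averaging over the position of the defect is from \cite{BSS}. The Brownian--Bessel description of the surroundings of a geodesic is due to Dauvergne, Sarkar and Vir\'ag \cite{DSV}; see also \cite{MSZ}. Our $\sigma$-finite walk measure is a relative of the one in \cite{NRY}. The treatment of thin excursions follows Ganguly and Hammond \cite{GH}.

\section{Preliminaries}\label{prelim}

We write $w=w_n=n^{2/3}$. Constants $C,c$ do not depend on $\e\le1$ or on the scales. Norms $\|\cdot\|_p$ refer to the i.i.d.\ law $\P$. For a path $\sigma$, the symbol $\sigma_t$ denotes both its vertex in row $t$ and the position of that vertex, and $W(\sigma)$ is the reward it collects.

\subsection{Passage times}

We use four known facts.

\smallskip\noindent\textbf{(P1)} Consider a strip of height at most $8n$. Let $K^T$ be the least $K\ge1$ such that
\[-\frac{3(x'-x)^2}{t'-t}-K\mathsf e\le T((x,t),(x',t'))-2(t'-t)\le-\frac{(x'-x)^2}{4(t'-t)}+K\mathsf e\]
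for all pairs in the strip joined by a path, where $\mathsf e=n^{1/3}\log(2+(|x|+|x'|)/w)$. Then $\P(K^T>u)\le Ce^{-cu}$. The appendix derives this from the standard tail estimates.

\smallskip\noindent\textbf{(P2)} The function $(2n^{1/3})^{-1}\big(T((2wx,ns),(2wy,nt))-2n(t-s)\big)$ converges in law, uniformly on compact subsets of $\{s<t\}$, to the directed landscape $\mathcal L(x,s;y,t)$ \cite{DOV,DV}. Its profiles are parabolic Airy$_2$ processes. They are locally absolutely continuous with respect to Brownian motion \cite{CH}, and the Tracy--Widom mean is negative.

\smallskip\noindent\textbf{(P3)} Almost surely the following holds for every $\mathcal L$-geodesic $\sigma$ on $[t_0,t_1]$ and all $t_0<s<s'<t'<t<t_1$. If $x,y$ are close enough to $\sigma(s),\sigma(t)$, then every geodesic from $(x,s)$ to $(y,t)$ agrees with $\sigma$ on $[s',t']$. This combines \cite[Theorem 1]{Bha} and \cite[Lemma 3.3]{DSV}.

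\smallskip\noindent\textbf{(P4)} The largest number of visits to a given vertical line by a geodesic in a strip of height $n$ exceeds $un^{1/3}$ with probability at most $Ce^{-cu}$ (\cite[Lemma 2.18]{GZ}, also stated in \cite[Section 3]{SSZ}).

\smallskip
We record a \emph{compactness principle}. Suppose that (P2) holds pathwise along a sequence, that $K^T$ is bounded, and that $X^W[0,n]=o(n^{1/3})$. Let $\sigma$ be a $T^W$-geodesic in the strip $[0,n]$ whose endpoints have positions $O(w)$. Along any fixed number of points of $\sigma$, $T$ is additive up to $o(n^{1/3})$. By (P1), $\sigma$ stays within $O(w)$ of the origin and $(\sigma_t-\sigma_s)^2\le Cn^{1/3}|t-s|$. Hence its rescaling converges uniformly, along a subsequence, to an $\mathcal L$-geodesic or a point.

\subsection{Gains}

Cutting a $T^W$-geodesic gives $X^W[s,u]\le X^W[s,t]+X^W[t,u]$. In particular $\lambda(2n)\le2\lambda(n)$. Along a $T$-geodesic, on the other hand, $X^W(v,v')$ is superadditive.

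\begin{lemma}\label{gain}
We have $\|X[s,s+n]\|_p\le C_pb(n)$ for all $s,p$, and $b(n)-Cn^{1/3}\le n\Xi\le b(n)$.
\end{lemma}

\subsection{Busemann functions}

Let $G$ and $F$ be the Busemann functions in the upward and downward vertical directions. They are defined up to additive constants and satisfy
\[G(v)=\omega_v+\max_\pm G(v+(\pm1,1)),\qquad F(v)=\omega_v+\max_\pm F(v+(\pm1,-1)).\]
Following the maximizers gives the \emph{forward} and \emph{backward geodesics} from $v$. Put $\hat F=F-\omega$.

Fix $s\le t$ of equal parity. By \cite[Theorem 3.7]{SS} and its reflection, the following families are independent:
\begin{itemize}
\item the increments of $F$ along row $s-1$ and of $G$ along row $t$, which are i.i.d.\ with the Laplace density $\frac14e^{-|\xi|/2}$;
\item the weights in rows $s,\dots,t-1$;
\item the i.i.d.\ Exp(1) \emph{dual weights} $\min_\pm G(v+(\pm1,-1))-G(v)$ above row $t$ and $\min_\pm F(v+(\pm1,1))-F(v)$ below row $s-1$.
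\end{itemize}
They determine $(\omega,F,G)$, and we call them the \emph{coordinates of the strip} $[s,t]$. Above row $t$, the function $-G$ is the last-passage process in the dual weights, started from its values on row $t$. The maximizing starting point for a vertex is its \emph{root}. The same description holds for $-F$, downward.

For $i\in\Z$, one of $i,i+1$ is a position in row $s-1$ and the other is a position in row $t$. Let $S(i)$ be the sum of $F$ and $G$ at these two vertices. Then $S$ is a random walk with Laplace steps, which come alternately from $F$ and $G$.

\subsection{An environment with a bi-infinite geodesic}

Let $R$ be the Laplace walk conditioned to stay positive (Lemma \ref{walk}). Let $\mu_i$ be the law under which $S(i)-S(i+\cdot)$ and $S(i)-S(i-\cdot)$ are independent copies of $R$ started at zero. Define a $\sigma$-finite measure $\M$ by replacing the law of $S$ with $\sum_{i\in\Z}\mu_i$, and keeping the law of the other coordinates. Let $\iota$ be the maximizer of $S$.

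\begin{lemma}\label{consistent}
The measure $\M$ does not depend on the strip. It is preserved when finitely many increments of $S$ are replaced by fresh Laplace variables.
\end{lemma}

So $\M$ is invariant under the translations and reflections of the lattice. Moreover, \emph{shifting finitely many increments has the same Radon--Nikodym derivative under $\M$ as under $\P$.}

By the recursions, $\M$-almost everywhere $\hat F+G$ has the same maximum $M$ on every row, and the unique maximizers form a geodesic $\pi$. The \emph{deficit} of $v$ is $M-\hat F(v)-G(v)$. Each vertex lies on $\pi$ with $\M$-measure $2$. Let $\P^*=\M(\,\cdot\mid\pi_0=0)$. By translation invariance of $\M$, the law $\P^*$ is invariant under recentering at $\pi_t$.

Fix a strip of height at most $8n$. Let $K\ge K^T$ be the least number such that its boundary values of $F$ and $G$ oscillate by at most $Kn^{1/3}\log(2+|x|/w)$ on every interval $[x,x+4w]$. For $r\ge1$, let $\N(r)$ be the event that some vertex of the strip with $|x|\le w$ has deficit at most $rn^{1/3}$. For even $t$, let $n^{1/3}Z_t$ be the deficit of $(0,t)$.

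\begin{lemma}\label{local}
\textup{(a)} $\M\big(\N(r),\ K+\log(2+|\iota|/w)>u\big)\le Cr^3e^{-c\sqrt u}\,w$ for $u\ge0$.

\textup{(b)} If $B$ has conditional probability at most $q$ given the increments of $S$ outside $[-4w,4w]$, then $\M(\N(r),B)\le Cr^3\sqrt q\,w$. Consequently, if $Y,A\ge0$ depend only on the weights in the strip and the increments in $[-4w,4w]$, and $\|A\|_{20}\le C$, then $\M[Y;\N(1+A)]\le Cw\|Y\|_8$.

\textup{(c)} On $\N(r)$ we have $Z_t\le C(K+r)^C$ throughout the strip. If $\hat F(v)+T(v,v')+G(v')\ge M-rn^{1/3}$ and one of $v,v'$ has $|x|\le w$, then the other has $|x|\le C(K+r)^Cw$.

\textup{(d)} Given $\iota$, both $\max_t|\pi_t-\iota|/w$ over the strip and the version of $K$ centered at $\iota$ are tight, uniformly in $n$.
\end{lemma}

Let $\mathcal T_t(d,a)$ be the event that a vertex of row $t$ at distance at least $d$ from $\pi_t$ has deficit at most $a$. A random variable is \emph{one-sided at $t$} if it is determined by $(\pi_{t-1},\pi_t)$ and $G$ on the rows $\ge t$, or by $(\pi_{t-1},\pi_t)$ and $F$ on the rows $<t$. These data determine the weights and $\pi$ on the corresponding side.

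\begin{lemma}\label{twin}
Let $t$ be even, $32\le d\le w$ and $1\le r\le\infty$. There is a variable $\Theta$, with all moments uniformly bounded given $\pi_t$, such that for $a>0$ and every $Y\ge0$ one-sided at $t$,
\[\M[Y;\,Z_t\le r,\ \mathcal T_t(d,a)]\le Cad^{-1/2}\,\M[\Theta Y;\,Z_t\le r+1].\]
Moreover $\M[\Theta^2;Z_t\le r]\le Cr^2w$.
\end{lemma}

\begin{lemma}\label{roots}
Use the coordinates of a strip with top row $0$. Let $\rho=o(w)$, and condition on a value $\iota=o(w)$. With probability tending to one, no vertex of row $n$ has its root in $[-\rho,\rho]$. On this event all forward geodesics from $[-\rho,\rho]$ reach row $n$ at the same vertex. That vertex and $G$ on the rows $\ge n$ are given by fixed functions of the dual weights and the values $G(x,0)$, $|x|>\rho$.
\end{lemma}

\section{Proof of Theorem \ref{main1}}\label{pf1}

Choose scales $n$ with $\e\log n\to\theta$. If $\theta<4/\kappa$, then Theorem \ref{main2} and Lemma \ref{gain} give $\Xi\le\lambda(n)n^{-2/3}\le n^{-2/3}$ for small $\e$. If $\theta>4/\kappa$, then some $m\le n$ has $b(m)\ge(C+1)m^{1/3}$, with $C$ as in Lemma \ref{gain}. Hence $\Xi\ge m^{-2/3}\ge n^{-2/3}$. It follows that $\e\log\Xi(\e)\to-8/(3\kappa)$, and \eqref{current} gives the theorem. \qed

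\section{Proof of Theorem \ref{main2}}\label{pf2}

Write $W_J$ for the restriction of $W$ to the rows in $J$. If $W$ has finite support, let $M^W$ be the maximum of $\hat F(v)+T^W(v,v')+G(v')$, with $v$ in a row below the support and $v'$ in a row above it. The choice of rows does not matter. Extending the maximizer by backward and forward geodesics gives the \emph{$W$-optimal path}. Its vertices have deficit at most $2X^W[-\infty,\infty]$. Define the effective strength
\[g(n)=\frac1n\,\M\big[M^{D_{[0,n)}}-M\big].\]
By Lemmas \ref{gain} and \ref{local}(b), $g(n)\le C\lambda(n)$ whenever $\lambda(n)\le1$.

A \emph{weak sequence} is a sequence of pairs $(\e,n)$ with $n\to\infty$ and $\lambda(n)\to0$. Along such a sequence we abbreviate $\lambda=\lambda(n)$ and $g=g(n)$.

\begin{proposition}\label{flow}
Along every weak sequence, $n^{-1/3}b(n)\le Cg+o(\lambda)$ and
\[g(2n)-g(n)=\frac{\kappa\log2}8\,g^2+o(\lambda^2)+O(\lambda/n).\]
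\end{proposition}

\subsection{Two lemmas}

The first lemma bounds the measure of nearly optimal excursions from $\pi$. Fix a large absolute constant $p_0$. A function of the weights in the strip $[-m,m]$ is \emph{split with size $y$} if, for every $t$, it is at most $Y^-+Y^+$. Here $Y^-\ge0$ depends on the rows of the strip below $t$, $Y^+\ge0$ depends on its other rows, and $\|Y^\pm\|_{p_0}\le y$. Gains and the quantities $\sup|T^W-T^{W'}|$ are subadditive in the time interval, so they are split with size equal to their $L^{p_0}$ norm.

\begin{lemma}\label{ties}
There is $\lambda_0>0$ with the following property. Let $\lambda(m)\le\lambda_0$ and $\alpha,\delta\in(0,1]$. Let $A,Y\ge0$ be split with sizes $\alpha m^{1/3}$ and $y$. Let $\mathcal E$ be the event that the strip $[-m,m]$ contains a path $\sigma$ such that
\begin{itemize}
\item $\sigma$ visits $\{|x|\le w_m\}$ and avoids $\pi$ during a time interval of length $\delta m$;
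\item every subpath, from $v$ to $v'$ say, has $(\omega+D)$-weight at least $T(v,v')-m^{1/3}$ and satisfies $\hat F(v)+T(v,v')+G(v')\ge M-A$.
\end{itemize}
Then $\M[Y;\mathcal E]\le C_\delta(\alpha+m^{-10})\,y\,w_m$.
\end{lemma}

Let $W=D_J$ with $J\subset[-n,n)$. Let $(t_-,t_+)$ be the maximal interval around $0$ on which the $W$-optimal path differs from $\pi$, with $t_\pm=0$ if it passes through $\pi_0$. Such an excursion must collect reward. If $m/2<t_+-t_-\le m\le n$, apply Lemma \ref{ties} to the excursion, with $A=3Y=3X[-m,m]$; for $m\le4$ use Lemma \ref{local}(b). For longer excursions, apply it to the whole path in $[-2n,2n]$. Summing over scales, we obtain for small $\lambda$ and $m\le n$
\begin{equation}\label{exc}
\M\big[X^W[t_-,t_+];\,t_+-t_-\le m\big]\le C(\lambda^2m+\lambda),\qquad \M\big[X^W[t_-,t_+]\big]\le C(\lambda^2n+\lambda).
\end{equation}
Replacing the excursion by the corresponding part of $\pi$ loses at most $X^W[t_-,t_+]$. Doing this at each multiple of $m$ gives
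\begin{equation}\label{pin}
\M\Big[M^{D_{[0,n)}}-M-\sum_{0\le i<n/m}X(\pi_{im},\pi_{(i+1)m})\Big]\le C\frac nm(\lambda^2n+\lambda),
\end{equation}
where the integrand is nonnegative.

The second lemma replaces the defect by a smooth deterministic potential. Fix a smooth even probability density $\phi$ supported in $[-1,1]$. For a power of two $k$, put $m=n/k$ and
\[V(x,t)=V(x)=g\,w_m^{-1}\phi(x/w_m).\]

\begin{lemma}\label{lln}
Consider a weak sequence.

\textup{(a)} For fixed $k$, uniformly in $J\subset[-n,n)$, we have $\M\big[(M^{V_J}-M-V_J(\pi))^2\big]=o(g^2n^{4/3})$.

\noindent If $k\to\infty$ slowly enough, then also the following hold for every $p$.

\textup{(b)} $\|X^V[s,t]\|_p\le C_p\,g\,(t-s)^{1/3}+o(\lambda n^{1/3})$ for $0\le s\le t\le n$.

\textup{(c)} $\M\big[\max_{0\le s\le t\le n}|X(\pi_s,\pi_t)-V_{[s,t)}(\pi)|^2\big]=o(\lambda^2n^{4/3})$.

\textup{(d)} $\big\|\sup|T^D-T^V|\big\|_p=o(\lambda n^{1/3})$, with the supremum over pairs in the strip $[0,n]$.
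\end{lemma}

\subsection{Proof of Proposition \ref{flow}}

The bound on $b(n)$ follows from Lemma \ref{lln}(b),(d). For a reward $W$, let $W^-$ and $W^+$ be its parts in the rows $<0$ and $\ge0$, and put
\[\mathcal I(W)=\M\big[M^W-M^{W^-}-M^{W^+}+M\big].\]
Then $2n(g(2n)-g(n))=\mathcal I(D_{[-n,n)})$.

\emph{Step 1: replacing the defect.} Let $e(W)$ be the amount by which $M^W$ drops when paths must pass through $\pi_0$. Under this constraint the gains from $W^-$ and $W^+$ add. So the integrand of $\mathcal I(W)$ equals $e(W)-e(W^-)-e(W^+)$. Also
\[0\le e(W)\le X^W[t_-,t_+],\qquad |e(W)-e(W')|\le2\sup|T^W-T^{W'}|.\]
Let $\delta,\delta'$ be small powers of two and $J=[-n,-\delta n)\cup[\delta n,n)$. We first compare $D_{[-n,n)}$ with $D_J$, and likewise their halves. If both excursions last at most $\delta'n$, use \eqref{exc}. Otherwise use Lemma \ref{ties} at scale $2n$, with $Y=2X[-\delta n,\delta n]$. For large $n$ this gives
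\[|\mathcal I(D_{[-n,n)})-\mathcal I(D_J)|\le(C\delta'+C_{\delta'}\delta^{1/3})\lambda^2n+C\lambda .\]

Next compare $D_J$ with $V_J$, where $k\to\infty$ slowly. Any excursion over time $0$ now lasts at least $\delta n$. No path collects more than $Ck^{2/3}gn^{1/3}=o(n^{1/3})$ from $V_J$. So Lemma \ref{ties} applies, with $A=3X[-n,n]+3X^V[-n,n]$ and $Y=2\sup|T^{D_J}-T^{V_J}|$. By Lemma \ref{lln}(b),(d),
\[|\mathcal I(D_J)-\mathcal I(V_J)|=o(\lambda^2n+\lambda).\]

\emph{Step 2: the potential as a change of measure.} Fix $k$ and $\delta$. For $-n\le s\le-\delta n$ put
\[\Gamma_s=M^{V_{[s,-\delta n)}+V_{[\delta n,n)}}-M^{V_{[s,-\delta n)}}.\]
Then $\mathcal I(V_J)=\sum_{-n\le s<-\delta n}\M[\Gamma_s-\Gamma_{s+1}]$. Use the coordinates of a strip from $s+1$ to $n$ or $n+1$. A reward in row $s$ has the same effect as adding $V$ to $F$ in that row. Let $\xi_x$ and $h_x$ be the increments of $F$ and $V$ there. By Lemma \ref{consistent},
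\[\M[\Gamma_s-\Gamma_{s+1}]=\M[(\Lambda-1)\Gamma_{s+1}],\qquad \log\Lambda=\tfrac12\sum_x(|\xi_x|-|\xi_x-h_x|).\]
We have $(\sum h_x^2)^{1/2}\le C_kg/n$, and $|\xi_x|-|\xi_x-h_x|=h_x\sgn\xi_x$ unless $|\xi_x|\le|h_x|$. Hence $\Lambda-1=\frac12\sum h_x\sgn\xi_x+o(g/n)$ in every $L^p$. The variable $\Gamma_{s+1}$ is at most $C_kgn^{1/3}$ and vanishes off $\N(1)$. Lemmas \ref{local}(b) and \ref{lln}(a) now give
\begin{equation}\label{response}
\mathcal I(V_J)=\sum_{-n\le s<-\delta n}\ \sum_{\delta n\le t<n}\M\Big[V(\pi_t)\sum_xh_x\tfrac12\sgn\xi_x\Big]+o(g^2n),
\end{equation}
where the inner sum runs over row $s$.

\emph{Step 3: evaluation.} Write $\frac12\sgn\xi=\frac18\xi+\xi^\perp$. Then $\xi^\perp$ is centered and uncorrelated with $\xi$. We claim that $\xi^\perp$ contributes $o(g^2n)$ to \eqref{response}. By Lemma \ref{local}(a),(b) we have uniform integrability, and may condition on $\iota$ with $\iota/w$, $s/n$ and $t/n$ convergent. By Lemma \ref{walk}(iv), $(n/g)\sum h_x\xi_x^\perp$ converges to a centered Gaussian, independent of $\mathcal L$ and of the limiting boundary profiles. By (P1) and (P2), the rescaled $\hat F+G$ on row $t$ converges jointly to a function of these latter objects. The limit has a unique maximizer by Lemma \ref{twin}, so $\pi_t/w$ converges to such a function too. This proves the claim.

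For the part $\frac18\xi$, sum by parts:
\[\tfrac18\sum_xh_x\xi_x=-\tfrac18\sum_x\big(V(x+2)-2V(x)+V(x-2)\big)F(x,s).\]
Condition on $\pi_t=y$ and use the coordinates of the strip $[t,t]$. By Lemma \ref{walk}(iv), $-F$ on row $t-1$, centered at $y$, converges to $\mathcal R+\mathcal B$ in the scaling of (P2). Below that row, $-F$ is a last-passage process in independent dual weights. Put $u=t-s$. Then (P2), with uniform integrability from (P1) and Lemma \ref{walk}(iii), gives
\[\M[-F(x,s)\mid\pi_t=y]=\text{const}+2u^{1/3}\,\m\Big(\frac{x-y}{2u^{2/3}}\Big)+o(n^{1/3}),\]
uniformly for $|x-y|\le 3w$. Vertices in a row have spacing $2$, and $\M(\pi_t=y)=2$. Up to $o(g^2/n)$, the $(s,t)$ term of \eqref{response} is therefore
\[\frac14\iint V''(x)V(y)\,2u^{1/3}\m\Big(\frac{x-y}{2u^{2/3}}\Big)dx\,dy=\frac1{8u}\iint V(x)V(y)\,\m''\Big(\frac{x-y}{2u^{2/3}}\Big)dx\,dy .\]
This remains true if $k\to\infty$ slowly, and then the right side is $(\kappa+o(1))g^2/(8u)$. Thus
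\[\mathcal I(V_J)=\frac{\kappa g^2n}8\int_\delta^1\!\!\int_\delta^1\frac{ds\,dt}{s+t}+o(g^2n).\]
The integral tends to $2\log2$ as $\delta\to0$. Letting $\delta\to0$ and then $\delta'\to0$ in Step 1 completes the proof. \qed

\subsection{The initial value and the sign of $\kappa$}

By stationarity, $\M[T(\pi_0,\pi_n)-2n\mid|\pi_0|\le w]=n(\E^*\omega_{(0,0)}-2)$. By Lemma \ref{local}(a),(c) the left side is $O(n^{1/3})$, so $\E^*\omega_{(0,0)}=2$. As $\e\downarrow0$, the ratio $(M^{D_{[0,n)}}-M)/\e$ decreases to the weight that $\pi$ collects on $\{0\}\times[0,n)$. Hence $g(n)\ge2\e$, and $g(n)/\e\to2$ for fixed $n$.

Let $\bar g(n)=\max_{m\le n}g(m)$. Since Proposition \ref{flow} holds along every weak sequence, there are $\lambda_1,n_1$ such that $\lambda(n)\le\lambda_1$ implies
\begin{equation}\label{compare}
\lambda(n)\le C\bar g(n),\qquad\text{and}\qquad|g(2n)-g(n)|\le C\bar g(n)\big(\bar g(n)+1/n\big)\ \text{ if }n\ge n_1 .
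\end{equation}
For the scales $m<n_1$ we used $b(m)\le\e m\le Cg(m)$. Since $\lambda(2n)\le2\lambda(n)$, induction gives $\lambda(n)\le C\e$ for $n\le\e^{-3}$. Between a fixed scale $n_2\ge n_1$ and $\e^{-3}$, the function $g$ then varies by $O(\e/n_2+\e^2\log(1/\e))$. Therefore
\begin{equation}\label{start}
g(n)=(2+o(1))\e\qquad\text{uniformly for }n\le\e^{-3}.
\end{equation}

\begin{proposition}\label{positive}
We have $\kappa>0$.
\end{proposition}
\begin{proof}
Let $\e\to0$ with $n\asymp\e^{-2}$, and put $g^\circ(n)=n^{-1}\M[X(\pi_0,\pi_n)]$. By \eqref{pin}, $|g-g^\circ|\le C\e^2$. We will show that $g^\circ(2n)-g^\circ(n)\ge c\e^2$ for small $\e$, with an absolute $c>0$. Summing over $i$ consecutive scales and comparing with Proposition \ref{flow} then gives $\frac12i\kappa\log2\ge ci-C$ for every $i$. This proves $\kappa>0$.

Work under $\P^*$, with $d=\delta w$ and $a\le\sqrt d$. By Lemma \ref{walk}(i),(iii), some vertex $v=(x,0)$ with $x\ge d$ has deficit at most $a$ with probability at least $ca/\sqrt d$. By Lemma \ref{twin} we may also require $x\le Ld$, for an absolute $L$. Let $\pi'$ consist of the backward and forward geodesics from $v$. It lies weakly to the right of $\pi$.

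Consider the following conditions on the forward geodesics from $[d,Ld]$: they join $\pi$ by row $n$; until then they and $\pi$ stay in $[-L'w,L'w]$; and each encloses with $\pi$ an area at least $c'nw$. Impose the first two conditions also on the backward geodesics, down to row $-n$. These conditions are one-sided. Their failure probability is as small as we wish if we choose first $\delta$ and then $L',c'$. This follows from Lemma \ref{roots}, Lemma \ref{local}(d) and the equicontinuity of geodesics. By Lemma \ref{twin} and Cauchy--Schwarz, the event $\mathcal G$ that $v$ exists and all the conditions hold has probability at least $ca/\sqrt d$.

Translate $D$ and $V$ to an even position $j$, and call the translated potential $V^j$. With $k\to\infty$ slowly, on $\mathcal G$ the gains for this defect satisfy
\begin{equation}\label{switch}
X(\pi_{-n},\pi_n)-X(\pi_{-n},\pi_0)-X(\pi_0,\pi_n)\ge(U_j-a-\mathrm{err}_j)_+,
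\end{equation}
where $U_j=V^j_{[-n,n)}(\pi')-V^j_{[-n,n)}(\pi)$. The term $\mathrm{err}_j$ is the sum of the errors in Lemma \ref{lln}(c),(d) for $[-n,0]$ and $[0,n]$, each of which is one-sided. On $\mathcal G$ we have $U_j=0$ for $|j|>2L'w$, $\sum_jU_j=o(gn)$, and $\sum_jjU_j\ge c'gnw/3$. Hence $\sum_j(U_j)_+\ge c''gn$.

Take $a=c''gn^{1/3}/(10L')$. By Lemmas \ref{twin}, \ref{local}(b) and \ref{lln},
\[\sum_{|j|\le2L'w}\E^*[\mathrm{err}_j;\mathcal G]=o(gn)\,a/\sqrt d.\]
The sum over $j$ of the $\P^*$-expectation of the left side of \eqref{switch} is $n(g^\circ(2n)-g^\circ(n))$. It is therefore at least $c\,gn\,a/\sqrt d\ge cg^2n$.
\end{proof}

\subsection{Integrating the flow}

Start at a scale $n\asymp\e^{-2}$, where \eqref{start} holds. From there on $\lambda/n=o(\lambda^2)$. For every small $\tau>0$ there is $\lambda_\tau>0$ such that, for small $\e$ and as long as $\lambda(n)\le\lambda_\tau$, the sequence $g$ increases, $\bar g\le2g$, and
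\[\Big|\frac1{g(n)}-\frac1{g(2n)}-\frac{\kappa\log2}8\Big|\le\tau .\]
This follows by induction from Propositions \ref{flow} and \ref{positive} and from \eqref{compare}. If $\e\log n\to\theta<4/\kappa$, we obtain $g(n)\sim2\e/(1-\kappa\theta/4)$ and $\lambda(n)=O(\e)$.

Now let $\theta>4/\kappa$. Since $1/g$ stays positive, for small $\tau$ the threshold $\lambda_\tau$ is passed before a scale $e^{\theta'/\e}$ with $\theta'<\theta$. Continue with one fixed value $\tau_*$. After boundedly many further scales, $\lambda$ exceeds the absolute constant $\lambda_*=\lambda_{\tau_*}$. So $\lambda_\e(n)\ge\lambda_*$ for small $\e$.

Finally, $\lambda_\e(n)$ is convex in $\e$. For small $\eta$ let $\e_\pm=(4/\kappa\pm\eta)/\log n$. We have shown that $\lambda_{\e_-}(n)\to0$ and $\lambda_{\e_+}(n)\ge\lambda_*$. Convexity gives $\liminf\lambda_\e(n)\ge\lambda_*(\theta-4/\kappa)/(2\eta)$. Let $\eta\to0$. \qed

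\section{Proofs of the lemmas}\label{lemmas}

\subsection{Proofs of Lemmas \ref{gain}--\ref{roots}}

\begin{proof}[Proof of Lemma \ref{gain}]
For every $s$ we have $\E X[s,s+n]\le2b$, where $b=b(n)$. Let $\tau_0=s$ and $\tau_{i+1}=\min\{t:X[\tau_i,t]>4b\}$. By independence of the rows and Markov's inequality, $\P(\tau_i\le s+n)\le2^{-i}$. Each of these intervals contributes at most $4b$ plus the largest single reward in the strip. That reward exceeds $(1+u)b$ with probability at most $e^{-u}$, because $b\ge\e\max(1,\log(n/2))$. The moment bound follows.

Subadditivity of $X$ gives $n\Xi\le b$. The supremum in $X[0,n]$ is attained by a pair with $v$ on the line and $v'$ one step after a vertex of the line. Join this pair to $(0,0)$ and $(0,n)$ and use (P1). We get $\E T^D((0,0),(0,n))\ge2n+b-Cn^{1/3}$. By superadditivity the left side is at most $(2+\Xi)n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{consistent}]
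Let $S,S'$ be the walks of two strips. Alternatively, adjoin independent Laplace variables, and obtain $S'$ by exchanging them with finitely many increments of $S$. Let $\M,\M'$ be the corresponding measures. Write $\iota_l$ for the maximizer of $S$ on $[-l,l]$, and put
\[\mathsf d_l=\mathsf h(S(\iota_l)-S(l))\,\mathsf h(S(\iota_l)-S(-l)),\qquad \mathsf h(y)=1+y/2.\]
If $B$ involves $S$ only on $[-l,l]$ and $|i|\le l$, then $\M(B,\iota=i)=\E[\mathsf d_l;B,\iota_l=i]$.

Each coordinate of one system depends on finitely many coordinates of the other. There is a fixed $\ell$ such that $S'$ on $[-l,l]$ involves $S$ only on $[-l-\ell,l+\ell]$. So for a local event $B$ and large $l$,
\[\M'(B,\iota'=i)=\E[\mathsf d'_l;B,\iota'_l=i]\ge\M\big[\mathsf d'_l/\mathsf d_{l+\ell};\ B,\ \iota'_l=i,\ |\iota|\le l\big].\]
The difference $S'(\pm l)-S(\pm(l+\ell))$ is bounded by a sum of boundedly many coordinates. By Lemma \ref{walk}(i),(iii) and Borel--Cantelli, $\M$-almost everywhere it is $O(\log l)$, while $\max S-S(\pm l)\ge l^{1/4}$ eventually. Hence $S'$ has a maximizer and the ratio tends to one. Fatou's lemma gives $\M'\ge\M$. The reverse inequality follows by symmetry.
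\end{proof}

\begin{proof}[Proof of Lemma \ref{local}]
Subtract $2$ from each weight, normalize the boundary values of $F$ and $G$ to vanish next to the origin, and measure space in units of $w$ and weight in units of $n^{1/3}$. Optimizing over the boundary point in (P1) gives, throughout the strip,
\[\hat F(x,t),\ G(x,t)\le CK^3(1+|x|)^{4/3}.\]
Vertical paths give $\hat F+G\ge-CK$ next to $x=0$, and so $M\ge-CK$. Together with the quadratic term in (P1), this proves (c).

Let $K_\iota$ be $K$ centered at $\iota$. Given $\iota$, it has an exponential tail by (P1) and Lemma \ref{walk}(iii). We have $M\ge\max S-CK_\iota$. A crossing from $x$ to $x'$, both within distance $z$ of $\iota$, has total value at most $S(x)+CK_\iota^2\log^2(2+z)-c(x'-x)^2$. By Lemma \ref{walk}(i), with probability close to one $\max S-S(x)\ge|x-\iota|^{1/4}$ whenever $|x-\iota|$ exceeds a large constant. So the endpoints of $\pi$ are tight, and (P1) gives (d).

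Put $Z=\max S-S(0)$ and $N=K+\log(2+|\iota|)$. Recenter at $\iota$. Then $\M(Z\le r)$ becomes the expected number of sites where $S\ge\max S-r$. This number has $L^2$ norm at most $Cr^2w$, by Lemma \ref{walk}(ii). If the farthest such site is at distance $z$ from $\iota$, then $N\le CK_\iota\log(2+z)$. Lemma \ref{walk}(i) and Cauchy--Schwarz give
\[\M(Z\le r,N>u)\le Cr^3e^{-c\sqrt u}w .\]
On $\N(r)$ we have $M\le r+CK^3$, and always $M\ge Z-CN^2$. Thus $Z\le r+CN^3$ on $\N(r)$. Summing over dyadic values of $N$ proves (a).

For (b), let $Z'$ be $Z$ computed with the increments in $[-4w,4w]$ set to zero. It differs from $Z$ by at most twice the oscillation of $S$ in this window, and so by at most $CK$. By Lemma \ref{consistent}, $\M(Z'\le r)\le2\M(Z\le r+C)\le Cr^2w$. Hence $\M(\N(r),B,N\le u)\le Cq(r+u^3)^2w$. Combine this with (a), for $u=C\log^2(2/q)$. Summing over dyadic values of $A$ then gives $\M(\N(1+A),Y>y)\le Cw\,\P(Y>y)^{1/4}$, which we integrate in $y$.
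\end{proof}

\begin{proof}[Proof of Lemma \ref{twin}]
Use the coordinates of $[t,t]$ and fix $\iota$. By symmetry, assume that $Y$ depends on $G$ and that the second vertex lies to the right. Then the gap $M-\sup_{i\ge\iota+d-2}S(i)$ is at most $a$. For $h\in\{0,2a,4a,\dots\}\cap[0,\sqrt d]$, lower the $F$-increments between $\iota+d/4$ and $\iota+d/2$ by equal amounts totalling $h$. This preserves $\iota$ and $Y$, raises $Z_t$ by at most one, and raises the gap by exactly $h$. So different values of $h$ have disjoint images.

By convexity of $|\cdot|$, the likelihood ratio of the original increments to the new increments $\xi$ is at most $\exp(Cd^{-1/2}|\sum\sgn\xi|)$. Let $\Theta$ be the sum of these bounds over the symmetric cases. Its moments are bounded by Lemma \ref{walk}(iii). Averaging over the at least $\sqrt d/(2a)$ values of $h$ and summing over $\iota$ proves the inequality. For the last assertion, recenter at $\iota$ and use Lemma \ref{walk}(ii) and Cauchy--Schwarz.
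\end{proof}

\begin{proof}[Proof of Lemma \ref{roots}]
Roots are monotone in the vertex, also when the starting points are restricted to a half-line. Let $v$ be a vertex of row $n$ next to $-Lw$. If $L$ is large, then with probability close to one the root of $v$ is left of $-\rho$, by (P1) and Lemma \ref{walk}(iii). The same then holds for all vertices left of $v$.

Now restrict the starting points for $v$ to $[-\rho,\infty)$. The function being maximized converges to $\mathcal R-\mathcal B$ plus an independent landscape profile. Since $\mathcal R\ge0$ and the rest is locally Brownian, the limit almost surely exceeds its value at $0$ somewhere in $(0,1)$. So with probability tending to one the restricted maximizer is right of $\rho$, for $v$ and all vertices to its right. This proves the first assertion.

The forward geodesic from $(x,t)$ and the dual geodesic from $(x,t+2)$ choose opposite vertices among $(x\pm1,t+1)$. Let $\gamma$ be the forward geodesic from $(x_0,0)$. By induction, the vertices of row $t+1$ left of $\gamma_t$ have roots $\le x_0$, and those right of it have roots $\ge x_0$. So for $|x_0|\le\rho$, $\gamma_n$ is the point that separates roots left of $-\rho$ from roots right of $\rho$. On our event, this point and $G$ on the rows $\ge n$ can be computed with the starting points in $[-\rho,\rho]$ deleted.
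\end{proof}

\subsection{Proof of Lemma \ref{ties}}

We first show that running beside a geodesic is expensive.

\begin{lemma}\label{thin}
There are $\rho_0,c_0,\lambda_0,\ell_0>0$ with the following property. Let $\gamma$ be the unique optimal crossing of a strip for given boundary data, possibly point-to-point. Let $\ell\ge\ell_0$ be a scale with $\lambda(\ell)\le\lambda_0$, and let $t_0<\dots<t_N$ be consecutive multiples of $\ell$ in the strip. With probability at least $1-C_pN^{-p}$, every path from row $t_0$ to row $t_N$ that avoids $\gamma$, and is within $\rho_0\ell^{2/3}$ of $\gamma$ at the times $t_i$, has $(\omega+D)$-weight at most $2N\ell-c_0N\ell^{1/3}$.
\end{lemma}
\begin{proof}
Condition on $\gamma$ and its weights. Optimality of $\gamma$ is decreasing in the other weights. By Harris's inequality we may therefore use a fresh environment and a deterministic $\gamma$. Let $2\ell+\ell^{1/3}Y_i$ be the largest passage time between the allowed intervals in rows $t_i$ and $t_{i+1}$. The weight in question is at most $\sum_i(2\ell+\ell^{1/3}Y_i+X[t_i,t_{i+1}])$, a sum of independent terms.

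For large $L$, small $\rho_0$ and large $\ell$, we have $\E\max(Y_i,-L)\le-3c_0$ uniformly in $\gamma$. For large displacements of $\gamma$ this follows from (P1). For bounded ones it follows from (P2), continuity of $\mathcal L$ and the negative Tracy--Widom mean. The truncated variables have bounded moments by (P1), as do the rescaled gains by Lemma \ref{gain}. Take $\lambda_0\le c_0$ and apply Rosenthal's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ties}]
For a power of two $u$ let $\ell_u=m/u^q$, where $q$ is a large absolute integer. Let $I$ be the interval on which $\sigma$ avoids $\pi$. Consider the conditions
\begin{itemize}
\item[(i)] $K\le u$, $A\le u\alpha m^{1/3}$ and $Y\le uy$;
\item[(ii)] $|\sigma_t-\pi_t|>\rho_0\ell_u^{2/3}$ for some multiple $t\in I$ of $\ell_u$.
\end{itemize}
Under (i), Lemma \ref{local}(c) gives $Z_t\le Cu^C$ and confines $\sigma$ to $|x|\le Cu^Cw_m$. By (P1), each subpath of duration $l\ge\delta m/4$ then has $(\omega+D)$-weight at least $2l-C_\delta u^Cm^{1/3}$. Choose $q$, and then $u_0=u_0(\delta)$, so that this exceeds $2l-c_0l\ell_u^{-2/3}$ for $u\ge u_0$. Thus if (i) holds and (ii) fails, the conclusion of Lemma \ref{thin} fails for $\pi$ on every run of blocks in $I$ of duration at least $\delta m/4$.

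Let $u\ge u_0$ be the least level with $\ell_u\ge\ell_0$ at which both conditions hold, and take $t$ from (ii). Then $\mathcal T_t(\rho_0\ell_u^{2/3},u\alpha m^{1/3})$ occurs. If $u>u_0$, a condition fails at level $u/2$. This forces one of the following events $B$, each of which is one-sided at $t$:
\begin{itemize}
\item one of the two parts of $A$ or of $Y$ exceeds $u/4$ times its size;
\item Lemma \ref{thin} fails, with block length $\ell_{u/2}$, on a run lying on one side of $t$;
\item one of $K^\pm$ exceeds $c\sqrt u$, where $K^\pm\le K$ are defined like $K$, using only the passage times and the outer boundary on one side of $t$.
\end{itemize}
For the last item, cut geodesics at row $t$ and complete the square in (P1). This gives $K\le C(K^-+K^+)^2$.

By Lemmas \ref{local}(a),(b) and \ref{thin}, each $B$ satisfies $\M(B,Z_t\le Cu^C)\le C_\delta u^{C-p_0/2}w_m$. There are at most $Cu^{2q}$ choices of $t$ and $B$. We may enlarge $\ell_0$ so that $\rho_0\ell_0^{2/3}\ge32$. By Lemma \ref{twin} and Cauchy--Schwarz, level $u$ contributes at most $C_\delta u^{C'-p_0/4}\alpha yw_m$, with $C'$ independent of $p_0$. At $u=u_0$ no event $B$ is needed. The sum over $u$ converges if $p_0$ is large.

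If there is no such level, then a condition fails at the last level $u\asymp m^{1/q}$. For large $p_0$, the same estimates bound the measure of this part of $\mathcal E$ by $C_\delta m^{-20}w_m$. By Cauchy--Schwarz and Lemma \ref{local}(b) it contributes at most $C_\delta m^{-10}yw_m$. That lemma also covers bounded $m$.
\end{proof}

\subsection{Proof of Lemma \ref{lln}}

\begin{proof}[Proof of (a)]
Let $\sigma$ be $V_J$-optimal. Then $0\le M^{V_J}-M-V_J(\pi)\le V_J(\sigma)-V_J(\pi)$. This vanishes off $\N(1)$ and is at most $C_kgw^{-1}\sum_{|t|\le n}\min(1,|\sigma_t-\pi_t|/w)$. The vertices of $\sigma$ have deficit at most $C_kgn^{1/3}=o(n^{1/3})$. By Lemmas \ref{local}(a),(c) and \ref{twin}, $\M(\N(1),|\sigma_t-\pi_t|>\delta w)=o(w)$ for each $\delta>0$, uniformly in $t$. This proves (a).
\end{proof}

\begin{proof}[Proof of (b)]
Let $L[s,t]$ be the supremum of $V(\gamma)$ over $T$-geodesics in the strip $[s,t]$. By (P4) and Minkowski's inequality, $\|L[s,t]\|_p\le C_pg(t-s)^{1/3}$.

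Fix $k$. The gain $X^V[s,t]$ is at most $V(\sigma)$ for a $T^V$-geodesic $\sigma$ with endpoints in $|x|\le w$. By the compactness principle, $\sigma$ converges along subsequences to an $\mathcal L$-geodesic. By (P3), each interior piece of the limit is a limit of $T$-geodesics. So $(X^V[s,t]-L[s,t])_+/(gn^{1/3})\to0$ in probability. This ratio is at most $C_k$, so it tends to zero in every $L^p$. The same then holds when $k\to\infty$ slowly.
\end{proof}

\begin{proof}[Proof of (c)]
Assume $k\lambda\to0$ and $m\to\infty$. Put
\[U_i=X(\pi_{im},\pi_{(i+1)m})-V_{[im,(i+1)m)}(\pi).\]
By \eqref{pin} and translation invariance, $\M[U_i]=o(\lambda m)$. We show that $\M[(\sum_iU_i)^2]=o(\lambda^2n^{4/3})$, where $i$ runs over the blocks in $[sn,tn]$ for fixed dyadic rationals $s<t$.

The sum $\sum|U_i|$ is at most $X[0,n]+L[0,n]$ and vanishes off $\N(1+2n^{-1/3}X[0,n])$. The largest value of $X+L$ on a subinterval of length $3\delta n$ has $L^p$ norm at most $C_p\delta^{1/4}\lambda n^{1/3}$. By Lemma \ref{local}(b), pairs of blocks at distance less than $\delta n$ contribute at most $C\delta^{1/4}\lambda^2n^{4/3}$.

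Let $\Psi_i$ be the sum of the $U_{i'}$ over blocks that start at least $\delta n$ after the end of block $i$, truncated at $\pm H\lambda n^{1/3}$. By the same lemma, applied to the third moment, the truncation costs at most $C\lambda^2n^{4/3}/H$ in total. It therefore suffices to prove, for fixed $\delta$ and $H$, that
\begin{equation}\label{decor}
\M[U_i\Psi_i]=o(\lambda m\cdot\lambda n^{1/3})\qquad\text{uniformly in }i.
\end{equation}

Use the coordinates of block $i$, and choose $w_m\ll\rho\ll\rho'\ll w$. Let $\mathcal F$ be generated by the weights of the block and the increments of $S$ in $[-\rho,\rho]$. By Lemma \ref{local}(a),(b) at scale $m$, the ratio $\M[|U_i|;|\iota|>zw_m]/(\lambda m)$ is uniformly small for large $z$. So we restrict $\M$ to $\{|\iota|\le zw_m\}$ and normalize it to a probability measure. We make three observations.

First, by Lemma \ref{local}(d), with probability tending to one $\pi$ crosses the block inside $[-\rho/2,\rho/2]$. Hence $U_i/(\lambda m^{1/3})$ is $\mathcal F$-measurable up to $o(1)$ in $L^1$.

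Second, by Lemma \ref{roots}, with probability tending to one $\Psi_i$ agrees with a function, obeying the same bound, of the dual weights and of $G$ on the part $|x|>\rho'$ of the top row. Here $G$ is normalized to vanish at $x=0$.

Third, the conditional law of this part of $G$ given $\mathcal F$ is, in probability, within $o(1)$ in total variation of a deterministic law. Indeed, given $\mathcal F$, the two outer parts of $\max S-S$ are conditioned walks. The values of $F$ and $G$ at $\pm\rho$ and the value $\max S$ are $o(\sqrt{\rho'})$ with probability tending to one. Take two such sets of data. By Lemma \ref{walk}(iv), the continuations can be coupled so that at $\pm\rho'/2$ the values of $F$ and $G$ differ by $o(\sqrt{\rho'})$, while $\max S-S$ is of order $\sqrt{\rho'}$. Remove the differences by shifting the increments of $F$ and $G$ evenly over $\rho'/2\le|x|\le\rho'$. The Laplace likelihood ratio of this shift tends to one, and so does the ratio of the normalizing factors $\mathsf h$. By Lemma \ref{walk}(i), the shift violates the constraint of staying below the maximum with probability $o(1)$. This proves the third observation.

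So $\Psi_i$ may be replaced in \eqref{decor} by a constant of size at most $H\lambda n^{1/3}$. Since $\M[U_i]=o(\lambda m)$, letting $z\to\infty$ proves \eqref{decor}.

By \eqref{pin}, superadditivity and the moment bounds, the sum of the block gains may be replaced by $X(\pi_{sn},\pi_{tn})$. Finally, $X(\pi_s,\pi_t)$ is monotone in the interval, and $L$ is uniformly small on short intervals. This gives the maximum over all $s\le t$.
\end{proof}

\begin{proof}[Proof of (d)]
By the moment bounds it suffices to prove convergence in probability. Fix $\tau>0$ and put $a=\tau\lambda n^{1/3}$.

\emph{Steering.} Let $0\le s<t\le1$ be dyadic, and let $P,Q$ be rational intervals, placed on the rows $sn,tn$ in the scaling of (P2). Let $E(P,Q)$ be the event that every $T$-geodesic from $P$ to $Q$ contains two vertices between which $|T^D-T^V|>a$. We claim that $\P(E(P,Q))\to0$.

Suppose not. Use the coordinates of $[sn,tn]$, and restrict $\iota$ to a window of length $w$ at distance $w$ from the convex hull of the positions in $P\cup Q$. Together with $E(P,Q)$, this event has $\M$-measure at least $cw$ along a subsequence. Add tents of height $Hn^{1/3}$ to $F$ inside $P$ and to $G$ inside $Q$. By Lemma \ref{local}(d), before this change the crossing between the two tips was within a tight multiple of $n^{1/3}$ of the optimum. It gains $2Hn^{1/3}$, while a crossing that misses $P$ or $Q$ gains at most $Hn^{1/3}$. So for large $H$, on most of our event the new $\pi$ runs from $P$ to $Q$.

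The change preserves $E(P,Q)$, and its log-likelihood ratio is tight by Lemma \ref{walk}(iii). Hence with $\M$-measure at least $c'w$, $\pi$ contains two vertices between which $|T^D-T^V|>a$. This contradicts (a) and (c), since $0\le X^V(\pi_{s'},\pi_{t'})-V_{[s',t')}(\pi)\le M^{V_{[0,n)}}-M-V_{[0,n)}(\pi)$ for $0\le s'\le t'\le n$. The claim is proved.

\emph{Compactness.} Suppose that $\sup|T^D-T^V|>3a$ with probability at least $\eta$ along a subsequence. With probability at least $\eta/2$ we can require the following in addition.
\begin{itemize}
\item $K^T\le C_\eta$, and both gains are at most $a$ on every time interval of length $\delta n$. This holds for small $\delta$ by (b) and Lemma \ref{gain}.
\item The first $N_n$ events in an enumeration of the $E(P,Q)$ fail, where $N_n\to\infty$ slowly.
\item For every geodesic with rational rescaled endpoints, every dyadic time interval $I$ inside it and every integer $H$, the conclusion of Lemma \ref{thin} holds on $nI$ once $\ell\ge\ell_0$. Here the number $N$ of blocks is fixed for each triple, so large that $c_0N\ell^{1/3}\ge Hn^{1/3}$ and the failure probabilities sum to at most $\eta/8$.
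\end{itemize}
Couple the environments so that (P2) holds almost surely. With positive probability all the requirements hold infinitely often. Fix such an outcome and subsequence.

Take $v,v'$ with $(T^W-T^{W'})(v,v')>3a$, where $\{W,W'\}=\{D,V\}$, and let $\sigma$ be the $T^W$-geodesic between them. Along $\sigma$ the difference $T^W-T^{W'}$ is subadditive. It is nonpositive on pieces that collect no reward from $W$, so we may assume that $v,v'$ have $|x|\le w$. The duration of $\sigma$ exceeds $2\delta n$. Along a further subsequence, $\sigma$ converges to an $\mathcal L$-geodesic on an interval $[t_0,t_1]$.

Choose closed dyadic intervals $I_1\subset(t_0,t_0+\delta)$ and $I_2\subset(t_1-\delta,t_1)$. By (P3) there are $P$ before $I_1$ and $Q$ after $I_2$ such that the two geodesics $\gamma^\pm$, joining their left ends and their right ends, have the same limit as $\sigma$ on $I_1\cup I_2$. On $nI_i$ the $(\omega+D)$-weight of $\sigma$ is at least $2n|I_i|-O(n^{1/3})$. By the third requirement, $\sigma$ eventually meets both $\gamma^-$ and $\gamma^+$ during each $nI_i$.

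Since $E(P,Q)$ fails, some geodesic $\gamma$ from $P$ to $Q$ has $|T^D-T^V|\le a$ between all its vertices. It lies between $\gamma^-$ and $\gamma^+$, so $\sigma$ meets it during each $nI_i$. Cutting $\sigma$ at two such meetings gives $(T^W-T^{W'})(v,v')\le3a$, a contradiction.
\end{proof}

\appendix
\section{Appendix}

The Laplace walk has exponential undershoots of mean $2$. Hence $\mathsf h(y)=1+y/2$ is harmonic for the walk killed at the time $\tau$ when it becomes negative. Let $R$ be the corresponding Doob transform.

\begin{lemma}\label{walk}
The following hold uniformly in the starting point $y\ge0$.

\textup{(i)} $P_y(\inf_{i\ge k}R_i\le r)\le C(1+r)k^{-1/2}$, and $P_y(\inf R\le a)=a/(2+y)$ for $0<a<y$.

\textup{(ii)} The number of visits to $[0,r]$ has $L^p$ norm at most $C_p(1+r)^2$.

\textup{(iii)} The increments between times $k\ge1$ and $l$ have density at most $1+Ck^{-1/2}|R_l-R_k|$ relative to the i.i.d.\ law. On any interval of length $w$, the partial sums of the even or of the odd increments oscillate by $\sqrt w$ times a variable with a uniformly exponential tail.

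\textup{(iv)} If $y=o(\sqrt w)$, then on the diffusive scale $w$ the process $R$ converges to a three-dimensional Bessel process. Jointly, the alternating sum of its increments $\xi$, and the sum of $\frac12\sgn\xi-\frac18\xi$ over one parity, converge to Brownian motions. The three limits are independent. In particular, under $\mu_0$ and in the scaling of (P2), $(-F,-G)$ converges to $(\mathcal R+\mathcal B,\mathcal R-\mathcal B)$.
\end{lemma}
\begin{proof}
For the free walk $Y$, Harris's inequality gives $\mathsf h(y)=E_y[\mathsf h(Y_k);\tau>k]\ge c\sqrt k\,P_y(\tau>k)$. So $E_y[1/\mathsf h(R_k)]=P_y(\tau>k)/\mathsf h(y)\le Ck^{-1/2}$. The maximal inequality for the supermartingale $1/\mathsf h(R)$ gives the first part of (i). The second follows from $P_y(\inf R>a)=\mathsf h(y-a)/\mathsf h(y)$.

After each visit to $[0,r]$, with probability at least $1/2$ there is no visit more than $C(1+r)^2$ steps later. This gives (ii).

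The conditional density in (iii) is at most $\mathsf h(R_l)/\mathsf h(R_k)$, and we average over $R_k$. The oscillation bound follows, after splitting $[0,w]$ dyadically. It applies equally to the last sum in (iv).

The convergence of $R$ is proved in \cite{CC}. After time $\delta w$, the joint convergence follows from Donsker's theorem and the explicit density, because the three free sums are asymptotically uncorrelated. By (iii), the contribution of $[0,\delta w]$ vanishes as $\delta\to0$. The final normalization uses $\operatorname{Var}\xi=8$.
\end{proof}

\begin{lemma}\label{smooth}
The function $\m$ is smooth.
\end{lemma}
\begin{proof}
Let $Q_l(x)=\max_{|y|\le l}\{\mathcal R(y)+\mathcal B(y)+\mathcal A(y)-y^2+2xy\}$. Then $\m(x)+x^2=\E Q_0+\sum_{l\ge1}\E[Q_l(x)-Q_{l-1}(x)]$. Absorb $2xy$ into $\mathcal B$ on $[-l,l]$. By the Cameron--Martin formula the $l$th term is smooth, with $i$th derivative at most $C_il^{i/2}\|Q_l(x)-Q_{l-1}(x)\|_2$. Because of the parabola, this norm decays faster than every power of $l$, locally uniformly in $x$.
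\end{proof}

\begin{proof}[Derivation of (P1)]
Write $l=t'-t$ and $z=x'-x$. The first order value of $T$ is $l+\sqrt{l^2-z^2}$, which lies between $2l-z^2/l$ and $2l-z^2/(2l)$. Consider a parallelogram of length of order $l$, width $l^{2/3}$ and slope bounded away from $\pm1$. Simultaneously for $v$ in its first third and $v'$ in its last third, $T$ is within $ul^{1/3}$ of its first order value, except with probability $Ce^{-cu}$. See \cite[Theorems 2.1 and 2.2]{SSZ}, which are taken from \cite{LR,BGZ}.

Pairs with $|x|\le w$, $|z|\le0.9l$, $l\asymp2^{-k}n$ and $\lfloor|z|/l^{2/3}\rfloor\asymp i$ are covered by $O((1+i)^C2^{5k/3})$ such parallelograms. Each violates the bounds of (P1), with error term $un^{1/3}$, with probability at most $C\exp(-c(u2^{k/3}+i^2))$. This is summable.

For $|z|>0.9l$ the lower bound follows from $T\ge0$. For the upper bound, $T$ is dominated by the passage time of an $l\times\lceil l/20\rceil$ rectangle, whose first order value is below $1.5l+O(1)$. So each pair fails with probability at most $Ce^{-c(l+un^{1/3})}$, by the one-point upper tail in \cite{LR}. Finally take a union bound over the translates by $iw$, with $u$ replaced by $u\log(2+|i|)$.
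\end{proof}

\end{document}
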